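\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{theorem}

\theorembodyfont{\rmfamily}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\theorembodyfont{\itshape}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\hocolim}{hocolim}

\def\CC{\mathbb C}
\def\FF{\mathbb F}
\def\ZZ{\mathbb Z}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\V{\mathscr V}
\def\X{\mathscr X}
\def\pc{^\wedge_p}
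\def\op{\mathrm{op}}
\def\pr{\mathrm{pr}}
\def\proof{\noindent{\em Proof.}\,\,}
\def\qed{\hfill$\square$\medskip}

\begin{document}

\title{A Peter--Weyl Theorem for $p$-Local Compact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}

A compact Lie group $G$ is a subgroup of some unitary group, so $BG$ is the homotopy quotient of the closed manifold $U(n)/G$ by $U(n)$.
In this form the Peter--Weyl theorem refers only to classifying spaces, and one can ask whether it holds for group-like objects that have no elements.
Fix a prime $p$, and call a space {\em $\FF_p$-finite} if its total mod $p$ homology is finite dimensional.

\begin{definition}
A {\em unitary embedding} of a $p$-complete space $X$ is a map $X\to BU(n)\pc$ whose homotopy fiber is $\FF_p$-finite.
\end{definition}

Table 1 lists the principal kinds of groups for which the question has been studied.

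\begin{center}
\begin{tabular}{|l|l|}
\hline
kind of group & existence of unitary embeddings\\
\hline\hline
compact Lie group & Peter--Weyl\\ \hline
connected $p$-compact group & \cite{AGMV,AG}, by classification\\ \hline
finite loop space & \cite{CC}, using the previous row\\ \hline
$p$-local finite group & \cite{CL}\\ \hline
$p$-local compact group & Theorem \ref{T1} below\\ \hline
\end{tabular}

\medskip Table 1.
\end{center}

The objects in the last row were introduced by Broto, Levi and Oliver \cite{BLO}.
A $p$-local compact group is a triple $\cG=(S,\cF,\cL)$.
Here $S$ is an extension of a finite $p$-group by $(\ZZ/p^\infty)^r$, the saturated fusion system $\cF$ prescribes the conjugations between subgroups of $S$, and $\cL$ is a category whose completed nerve $B\cG:=|\cL|\pc$ serves as classifying space.
All the other rows give examples \cite{BLO,BLO14}, and there are further exotic examples \cite{GLR}.
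Two methods have been used to construct embeddings.

\medskip
\noindent{$\bullet$ \it Classification:}
A connected $p$-compact group is the product of a completed Lie group and finitely many exotic factors from an explicit list.
The exotic factors are embedded one at a time.
At $p=2$ this relies on Ziemia\'nski's representation of $DI(4)$ \cite{Zie}.

\medskip
\noindent{$\bullet$ \it Obstruction theory:}
Call a representation of $S$ {\em stable} if its character is constant on $\cF$-conjugacy classes.
One starts from a faithful stable representation and tries to extend a multiple of it from $BS$ to $B\cG$.
Castellana and Libman \cite{CL} did this when $S$ is finite.
For general $S$, Cantarero and Castellana \cite{CC} constructed faithful stable representations and found sufficient conditions for an extension to exist.
Their conditions cover the Clark--Ewing and Aguad\'e--Zabrodsky $p$-compact groups and some exotic $3$-local examples.

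\medskip
As far as we know, the general case has remained open.
The difficulty is that the obstructions lie in higher limits of free $\ZZ_p$-modules, where they have no evident reason to be torsion.

\subsection{Contractible groups}

Our construction has an analog in the work of Gepner and Henriques \cite{GH}.
They show that an orbispace is determined up to homotopy by the spaces of maps into it from the orbits $BH$, and that every diagram of spaces on the category of orbits comes from an orbispace.
They then construct very large groups $G$ in which, among other things, the centralizers of the relevant subgroups are contractible.
Since the value of $BG$ at the orbit $BH$ is assembled from the classifying spaces of these centralizers, nothing obstructs the construction of maps to $BG$.
As a result, every cellular orbispace with representable attaching maps is a quotient of a space by $G$.

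Centralizers in $U(n)$ have rational homotopy groups, and the resulting obstructions can have infinite order (Example \ref{gerbe}).
We replace $U(n)$ by the discrete group $GL_n(k)$, where $k$ is the algebraic closure of a finite field of characteristic $\ell\ne p$.
Its classifying space has the same $p$-completion as $BU(n)$.
Its centralizers, after a group completion performed separately at each orbit, are contractible up to torsion.
Table 2 compares the three targets.

\begin{center}
\begin{tabular}{|l||c|c|c|}
\hline
 & the groups of \cite{GH} & $U(n)$ & $GL_n(k)$\\
\hline\hline
centralizers & contractible & $\prod U(m_i)$ & $\prod GL_{m_i}(k)$\\ \hline
stable obstruction coefficients & zero & torsion-free & torsion\\ \hline
completes to $BU(n)\pc$ & no & yes & yes\\ \hline
\end{tabular}

\medskip Table 2.
\end{center}

The substitution is possible because the orbits that make up $|\cL|$ are classifying spaces of discrete, locally finite groups.
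It is essential to solve the obstruction problem first and to complete at $p$ afterwards.

\subsection{Statement of results}

\begin{theorem}\label{T1}
The classifying space of every $p$-local compact group admits a unitary embedding.
\end{theorem}

The proof does not use the classification of $p$-compact groups.
In particular it gives a case-free proof of the second and third rows of Table 1.
Our second result says that stability is the only obstruction to extending a representation, up to a multiple which does not depend on the representation.

\begin{theorem}\label{T2}
Let $\cG=(S,\cF,\cL)$ be a $p$-local compact group.
There is an integer $N\ge 1$, depending only on $\cG$, with the following property.
For every stable representation $\rho:S\to U(n)$ there is a map $B\cG\to BU(Nn)\pc$ whose restriction to $BS$ is homotopic to $B(\rho^{\oplus N})$.
If $\rho$ is faithful, this map is a unitary embedding.
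\end{theorem}

Section \ref{s:diag} treats general diagrams of orbits and makes no use of fusion systems.
Section \ref{s:fus} applies it to $p$-local compact groups.
The uniformity in Theorem \ref{T2} comes from comparing the Frobenius automorphism of $k$ with the unstable Adams operations of Junod, Levi and Libman \cite{JLL}.

Several ingredients are borrowed.
Studying vector bundles through higher limits over an orbit category goes back to Jackowski and Oliver \cite{JO}.
Removing torsion obstructions by passing to direct sums is used by L\"uck and Oliver \cite{LO} and by Pardon \cite{Par} for finite isotropy groups.
The closest precedent for our change of target is \cite{CL}, where wreath products with symmetric groups are used.
The properties of $GL_n(k)$ that we need are due to Quillen and to Friedlander and Mislin, and the use of Galois symmetry to separate weights is an idea of Sullivan.
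The existence of faithful stable representations is a result of \cite{CC}; we include a proof.

\subsection{A convention concerning completions}

We write $X\pc$ for the Bousfield localization of $X$ with respect to mod $p$ homology, and call the local spaces $p$-complete.
This agrees with the Bousfield--Kan completion on $p$-good spaces, which include $|\cL|$ and $BGL_n(k)$.
It preserves finite products, and $\map(A,Y)$ is $p$-complete whenever $Y$ is.
Diagrams of spaces and spectra are understood to be homotopy coherent.
Representations are finite dimensional, and are not subject to any continuity condition.

\section{Diagrams of Orbits}\label{s:diag}

\subsection{Conventions and examples}

A group $P$ is {\em discrete $p$-toral} if it has a normal subgroup $P_0\cong(\ZZ/p^\infty)^r$ whose index is a power of $p$.
The subgroup $P_0$ is the largest divisible subgroup, so it is respected by all homomorphisms.
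Subgroups of $P$ are again discrete $p$-toral, and $P$ is the union of an increasing sequence of finite $p$-groups.

\begin{definition}
A finite category $\cO$ is {\em bounded} by an integer $d\ge1$ if $\lim^s\Phi=0$ for all $s>d$ and all functors $\Phi$ from $\cO^\op$ to $\ZZ_{(p)}$-modules.
An {\em orbit diagram} is a functor $\X$ from a bounded category $\cO$ to spaces, such that each $\X(c)$ is homotopy equivalent to $BP_c$ for a discrete $p$-toral group $P_c$.
We write $\|\X\|$ for its homotopy colimit.
\end{definition}

A morphism $c\to c'$ determines a conjugacy class of homomorphisms $P_c\to P_{c'}$.

\begin{definition}
A {\em compatible family} $\rho$ of rank $n$ consists of unitary representations $\rho_c:P_c\to U(n)$ such that, for each morphism $c\to c'$, the pullback of $\rho_{c'}$ is isomorphic to $\rho_c$.
It is {\em faithful} if every $\rho_c$ is injective.
A {\em realization} of $\rho$ is a map $\|\X\|\to BU(n)\pc$ whose restriction to each $\X(c)$ is homotopic to $B\rho_c$.
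We write $N\rho$ for the $N$-fold direct sum.
\end{definition}

\begin{example}
A finite poset is bounded.
Thus a complex of discrete $p$-toral groups over a finite polyhedron is an orbit diagram.
\end{example}

We shall show that every compatible family has a realizable multiple.
The next example shows that this fails if the groups are allowed to be connected.
It is the homotopical form of the example recalled in the introduction of \cite{Par}.

\begin{example}\label{gerbe}
Let $X\to S^3$ be the homotopy fiber of a generator $S^3\to K(\ZZ,3)$.
Its own fibers are copies of $BS^1$, so $X$ is a homotopy colimit of such spaces over the face poset of a triangulation of $S^3$.
The standard character of $S^1$ defines a compatible family.
No multiple of it is realizable, since its first Chern class has infinite order while $H^2(X;\ZZ_p)=0$.
\end{example}

\subsection{Representations in characteristic $\ell$}

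Fix a prime $\ell\neq p$, and let $k$ be an algebraic closure of $\FF_\ell$.
We use the following results of Quillen \cite{Qu71,Qu72} and Friedlander--Mislin \cite{FM}.

\begin{enumerate}
\item[(K1)] For $i>0$ the group $K_{2i}(k)$ is zero and $K_{2i-1}(k)$ is a torsion group.
If $q$ is a power of $\ell$, the automorphism $x\mapsto x^q$ of $k$ acts on $K_{2i-1}(k)$ as multiplication by $q^i$.
\item[(K2)] We have $H^*(BGL_m(k);\FF_p)=\FF_p[c_1,\ldots,c_m]$ with $|c_i|=2i$.
Restriction from $GL_{m+1}(k)$ kills $c_{m+1}$ and preserves the other generators.
Moreover $BGL_\infty(k)\pc\simeq BU\pc$.
\item[(K3)] There are an isomorphism $\iota:\mu_{p^\infty}(k)\to\mu_{p^\infty}(\CC)$ and homotopy equivalences $h_m:BGL_m(k)\pc\to BU(m)\pc$.
On the group of diagonal matrices with entries in $\mu_{p^\infty}(k)$, the map $h_m$ is induced by $\iota$.
\end{enumerate}

We use $\iota$ to define Brauer characters.
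Note that a complex representation of a discrete $p$-toral group $P$ is unitarizable: diagonalize $P_0$ and then average over $P/P_0$.

\begin{lemma}\label{brauer}
Let $P$ be a discrete $p$-toral group.
Representations of $P$ over $k$ or over $\CC$ are semisimple, and are determined up to isomorphism by their Brauer characters, respectively their characters.
Equality of characters defines a bijection $\sigma\mapsto\sigma^\CC$ from isomorphism classes over $k$ to isomorphism classes over $\CC$.
For $\sigma:P\to GL_m(k)$ we have $h_m\circ B\sigma\simeq B\sigma^\CC$.
\end{lemma}

\proof
Write $P=\bigcup P_j$ with $P_j$ finite.
For finite $p$-groups the first two assertions are classical.
Given a representation $V$, the subalgebra of $\mathrm{End}(V)$ spanned by $P$ is already spanned by some $P_j$.
Hence $V$ is semisimple.
Applying the same remark to $V\oplus V'$ shows that $\Hom_P(V,V')=\Hom_{P_j}(V,V')$ for large $j$, so $V$ is determined by its character.

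Given a representation over one of the two fields, choose representations $V_j$ of $P_j$ over the other field with the same character.
Then $V_{j+1}|_{P_j}\cong V_j$, and a choice of such isomorphisms yields a representation of $P$.
This proves that $\sigma\mapsto\sigma^\CC$ is a bijection.

Every map $BP\to BU(m)\pc$ is homotopic to $B\tau$ for some unitary representation $\tau$ \cite[Theorems 6.3 and 9.10]{BLO}, and for finite $P$ the isomorphism class of $\tau$ is unique \cite{DZ}.
Choose $\tau$ with $h_m\circ B\sigma\simeq B\tau$.
For $x\in P$, the restriction of $\sigma$ to $\langle x\rangle$ is diagonalizable.
By (K3) and uniqueness, $\tau$ and $\sigma^\CC$ have isomorphic restrictions to $\langle x\rangle$.
So they have the same character.
\qed

From now on we regard compatible families as families of representations over $k$.
By Lemma \ref{brauer}, realizing one amounts to constructing a map to $BGL_n(k)\pc$ with the prescribed restrictions.

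\begin{lemma}\label{conn}
For $m\ge1$, the homotopy fiber of $BGL_m(k)\pc\to BGL_\infty(k)\pc$ is $2m$-connected, and its homotopy groups are $\ZZ_{(p)}$-modules.
\end{lemma}

\proof
By (K2) and (K3), both spaces are simply connected, and their homotopy groups are finitely generated $\ZZ_p$-modules.
By (K2), the map is an isomorphism on mod $p$ homology in degrees at most $2m+1$.
Now apply the mod $p$ Hurewicz theorem and Nakayama's lemma.
\qed

\subsection{The $K$-theory of a compatible family}\label{s:K}

Let $\X$ be an orbit diagram over a category $\cO$ bounded by $d$, and let $\rho$ be a compatible family of rank $n$.
Let
\[
\V:=\coprod_{m\ge0}BGL_m(k)
\]
be the nerve of the groupoid of finite dimensional $k$-vector spaces.
It is an $E_\infty$-monoid under direct sum.
Evaluating it on the orbits of $\X$, we get a contravariant functor $c\mapsto\map(\X(c),\V)$ from $\cO$ to $E_\infty$-monoids.
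Its value at $c$ is the nerve of the groupoid of representations of $P_c$ over $k$.

\begin{definition}
Let $I_c$ be the finite set of isomorphism classes of simple summands of $\rho_c$.
Let $M(c)\subset\map(\X(c),\V)$ be the union of the components corresponding to direct sums of members of $I_c$.
Let $K(c)$ be the $p$-localization of the connective spectrum obtained by group completing $M(c)$.
\end{definition}

Given $c\to c'$, the pullback of a summand of $\rho_{c'}$ is a summand of $\rho_c$.
Hence $M$ is a subfunctor of $\map(\X(-),\V)$, and $K$ is a functor from $\cO^\op$ to spectra.
For each fixed $c$, Schur's lemma shows that
\begin{equation}\label{schur}
\V^{I_c}\longrightarrow M(c),\qquad (U_\alpha)_{\alpha\in I_c}\longmapsto\bigoplus_{\alpha}\alpha\otimes_k U_\alpha
\end{equation}
is an equivalence of $E_\infty$-monoids.
Therefore
\begin{equation}\label{piK}
\pi_tK(c)\cong\big(K_t(k)\otimes\ZZ_{(p)}\big)^{I_c}.
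\end{equation}

The classes of the $\rho_c$ form an element $[\rho]$ of $\lim\pi_0K$.
This group is the term $E_2^{0,0}$ of the spectral sequence
\begin{equation}\label{ss}
E_2^{s,t}=\lim\nolimits^s\pi_tK\ \Longrightarrow\ \pi_{t-s}\holim K
\end{equation}
of Lemma \ref{holim}.
We say that an element of $E_2^{0,0}$ {\em lifts} if it comes from $\pi_0\holim K$.

\begin{proposition}\label{torsion}
There is an integer $N\ge1$ such that $N[\rho]$ lifts.
\end{proposition}

\proof
By (K1) and (\ref{piK}), the functor $\pi_tK$ takes values in torsion groups for $t>0$.
By Lemma \ref{holim}(a), the groups $E_2^{s,t}$ with $t>0$ are then torsion, and so are their subquotients $E_r^{s,t}$.
The differential $d_r$ maps $E_r^{0,0}$ to $E_r^{r,r-1}$.
Thus, if a multiple of $[\rho]$ survives to the page $E_r$, a further multiple survives to $E_{r+1}$.
Only $d_2,\ldots,d_d$ can be nonzero, so the result follows from Lemma \ref{holim}(b).
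\qed

\subsection{Destabilization}

A lift of $N[\rho]$ is a virtual object.
We now convert it into a map of finite rank, and this is the point at which we complete.

\begin{proposition}\label{destab}
Suppose that $N\ge d$ and that $N[\rho]$ lifts.
Then $N\rho$ has a realization.
\end{proposition}

\proof
Let $M_N(c)\subset M(c)$ be the component of $N\rho_c$, and let $K_N(c)\subset\Omega^\infty K(c)$ be the component of its class.
Since $\rho$ is compatible, these are subfunctors, and there is a natural map $M_N\to K_N$.
Put
\[
Y(c):=M_N(c)\pc,\qquad Z(c):=K_N(c)\pc .
\]
A lift of $N[\rho]$ gives a point of $\holim K_N$, and hence a point $z$ of $\holim Z$.

Let $m_\alpha\ge1$ be the multiplicity of $\alpha\in I_c$ in $\rho_c$.
By (\ref{schur}) and the group completion theorem, the map $Y(c)\to Z(c)$ is equivalent to the product of stabilization maps
\[
\prod_{\alpha\in I_c}BGL_{Nm_\alpha}(k)\pc\longrightarrow\prod_{\alpha\in I_c}BGL_\infty(k)\pc .
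\]
Taking homotopy fibers of $Y\to Z$ over $z$ produces a diagram of spaces on $\cO^\op$.
By Lemma \ref{conn} and the inequality $Nm_\alpha\ge d$, these spaces are $d$-connected, and their homotopy groups are $\ZZ_{(p)}$-modules.
By Lemma \ref{holim}(c) the homotopy limit of this diagram is nonempty.
Therefore $\holim Y$ is nonempty.

By definition $M_N(c)$ is a component of $\map(\X(c),BGL_{Nn}(k))$.
So there is a natural map
\[
M_N(c)\longrightarrow\map\big(\X(c),BGL_{Nn}(k)\pc\big).
\]
Its target is $p$-complete, so it factors naturally through $Y(c)$.
Passing to homotopy limits gives a map
\[
\holim Y\longrightarrow\map\big(\|\X\|,BGL_{Nn}(k)\pc\big).
\]
Let $f$ be any point in its image.
Since $Y(c)$ is connected, the restriction of $f$ to $\X(c)$ is homotopic to $B(N\rho_c)$.
By Lemma \ref{brauer}, $h_{Nn}\circ f$ is a realization of $N\rho$.
\qed

A multiple of an element that lifts also lifts.
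Propositions \ref{torsion} and \ref{destab} therefore combine to give the following result.

\begin{theorem}\label{general}
Every compatible family on an orbit diagram has a multiple that admits a realization.\qed
\end{theorem}

\subsection{Faithful families}

\begin{proposition}\label{finite}
Let $f:\|\X\|\to BU(n)\pc$ be a realization of a faithful family $\rho$.
Then the induced map $\|\X\|\pc\to BU(n)\pc$ is a unitary embedding.
\end{proposition}

\proof
For a space $A$ over $BU(n)\pc$, write $F(A)$ for the homotopy fiber of its structure map.
The functor $F$ preserves homotopy colimits.
There is a fibration $U(n)\pc\to F(A)\to A$, whose Serre spectral sequence has untwisted coefficients because $BU(n)\pc$ is simply connected.
It follows that $F$ preserves mod $p$ homology equivalences.
So it is enough to show that $F(\|\X\|)$ is $\FF_p$-finite.

Fix $c$, and write $P=P_c$ as an increasing union of finite subgroups $P_j$.
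The space $F(BP_j)$ has the mod $p$ homology of the homotopy fiber of $B\rho_c:BP_j\to BU(n)$.
As $\rho_c$ is injective, that fiber is the closed manifold $U(n)/P_j$, of dimension $n^2$.
Taking the colimit over $j$ shows that $H_i(F(BP);\FF_p)=0$ for $i>n^2$.

The space $BP_0$ has the mod $p$ homology of $(\CC P^\infty)^r$, and $P/P_0$ is finite.
So $H_*(BP;\FF_p)$ is finite dimensional in each degree.
By the Serre spectral sequence the same holds for $F(BP)$.
Thus $F(\X(c))$ is $\FF_p$-finite for every $c$.

Finally, consider the spectral sequence
\[
\lim\nolimits^s H^t\big(F(\X(-));\FF_p\big)\ \Longrightarrow\ H^{s+t}\big(F(\|\X\|);\FF_p\big).
\]
Its terms vanish unless $s\le d$ and $t\le n^2$, and they are finite by Lemma \ref{holim}(a).
\qed

\section{$p$-Local Compact Groups}\label{s:fus}

\subsection{The orbit diagram of a fusion system}

Fix a $p$-local compact group $\cG=(S,\cF,\cL)$ in the sense of \cite[Definitions 2.2, 4.1 and 4.2]{BLO}.
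The category $\cF$ has the subgroups of $S$ as objects, and its morphisms are injective homomorphisms, including those induced by conjugation in $S$.
The objects of $\cL$ are the {\em centric} subgroups, meaning those whose $\cF$-conjugates all contain their centralizers in $S$.
There are a functor $\pr:\cL\to\cF$ and injections $\delta_P:P\to\Aut_\cL(P)$ satisfying
\begin{equation}\label{axC}
f\circ\delta_P(x)=\delta_Q\big(\pr(f)(x)\big)\circ f\qquad\text{for } f:P\to Q \text{ and } x\in P.
\end{equation}
The group $Q$ acts freely on $\mathrm{Mor}_\cL(P,Q)$, with quotient $\mathrm{Inn}(Q)\backslash\Hom_\cF(P,Q)$.
These quotients are the morphism sets of the {\em centric orbit category} $\cO^c$.

Put $T:=S_0$ and $W:=\Aut_\cF(T)$, and let $e$ be the exponent of $S/T$.
For $P\le S$, let $H(P)\le W$ be the subgroup fixing all the elements $x^e$ with $x\in P$, and set
\[
P^\bullet:=P\cdot\big(T^{H(P)}\big)_0 .
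\]
We use the following facts from \cite{BLO}.

\begin{enumerate}
\item[(F1)] The sets $\mathrm{Inn}(Q)\backslash\Hom_\cF(P,Q)$ are finite. In particular $W$ is finite.
Every morphism of $\cF$ from a subgroup of $T$ to $T$ is the restriction of an element of $W$ (Lemmas 2.4 and 2.5).
\item[(F2)] The subgroups $P^\bullet$ fall into finitely many conjugacy classes, and $(P^\bullet)^\bullet=P^\bullet$.
Every morphism $P\to Q$ of $\cF$ extends uniquely to a morphism $P^\bullet\to Q^\bullet$ (Lemma 3.2 and Proposition 3.3).
\end{enumerate}

Choose one representative from each $\cF$-conjugacy class of centric subgroups with $P=P^\bullet$.
The group $S$ is among them.
Let $\cL_0\subset\cL$ and $\cO\subset\cO^c$ be the full subcategories on these representatives.
By (F1) and (F2), the category $\cO$ is finite.
Let $\X(P)$ be the nerve of the comma category of $\cL_0\to\cO$ over $P$.

\begin{enumerate}
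\item[(F3)] There are equivalences $\hocolim_\cO\X\simeq|\cL_0|\simeq|\cL|$.
The inclusion of the object $(P,\mathrm{id})$, whose automorphism group is $\delta_P(P)$, gives an equivalence $BP\simeq\X(P)$.
Under these equivalences, the class of $\varphi\in\Hom_\cF(P,Q)$ induces $B\varphi$ up to homotopy (Propositions 4.5 and 4.6).
\item[(F4)] Restriction from $\cO^c$ to $\cO$ does not change higher limits of contravariant functors.
If such a functor $\Phi$ on $\cO^c$ takes values in $\ZZ_{(p)}$-modules and vanishes outside the isomorphism class of $Q$, then $\lim^*\Phi\cong\Lambda^*(\Out_\cF(Q);\Phi(Q))$ (Propositions 5.2 and 5.4).
\end{enumerate}

Here $\Lambda^*(\Gamma;-)$ denotes the functors of Jackowski, McClure and Oliver.
For a finite group $\Gamma$ they vanish in degrees greater than $\log_p|\Gamma|$; see \cite[Section III.5]{AKO}.

\begin{lemma}\label{isdiag}
The functor $\X$ is an orbit diagram, and $\|\X\|\pc\simeq B\cG$.
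The restrictions of a stable representation of $S$ form a compatible family on $\X$.
\end{lemma}

\proof
Every endomorphism in $\cO^c$ is invertible.
Hence a functor on the finite category $\cO^\op$ has a finite filtration whose quotients are each supported on a single object $Q$, and each quotient extends by zero to $\cO^c$.
By (F4), its higher limits vanish above degree $\log_p|\Out_\cF(Q)|$.
So $\cO$ is bounded.
The remaining assertions follow from (F3) and Lemma \ref{brauer}.
\qed

\subsection{Stable representations}

Let $E\subset T$ be the set of elements that are $\cF$-conjugate to an element of $S\smallsetminus T$.
It is invariant under $W$.

\begin{lemma}\label{vanish}
There is a unitary representation $\tau_0$ of $T$ which contains the trivial representation and whose character vanishes on $E$.
\end{lemma}

\proof
For a subgroup $H\le W$ put
\[
D_H:=(T^H)_0,\qquad D'_H:=\{t\in T\mid t^e\in T^H\}.
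\]
A divisible subgroup of $D'_H$ consists of $e$-th powers of its own elements, so it lies in $T^H$.
Thus $(D'_H)_0=D_H$, and $D'_H/D_H$ is finite.

Let $t\in E$, and choose a morphism $\varphi:\langle t\rangle\to S$ in $\cF$ with $\varphi(t)\notin T$.
Let $H=H(\langle t\rangle)$ be the stabilizer of $t^e$ in $W$, so that $t\in D'_H$.
By (F2), $\varphi$ extends to $\langle t\rangle^\bullet=\langle t\rangle D_H$.
The extension carries the divisible group $D_H$ into $T$, and therefore $t\notin D_H$.
We have shown that
\[
E\subset\bigcup_{H\le W}\big(D'_H\smallsetminus D_H\big).
\]

Since $\mu_{p^\infty}(\CC)$ is divisible, each character of $D'_H/D_H$ extends from $D'_H$ to $T$.
Choose one extension of each, extending the trivial character trivially, and let $\tau_H$ be their direct sum.
On $D'_H$ this is the regular representation of $D'_H/D_H$, so its character vanishes on $D'_H\smallsetminus D_H$.
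Take $\tau_0:=\bigotimes_H\tau_H$.
\qed

\begin{proposition}[compare \cite{CC}]\label{stable}
Every unitary representation $\sigma$ of $S$ is a summand of a stable one.
In particular there is a faithful stable representation.
\end{proposition}

\proof
Put
\[
\tau:=\bigoplus_{w\in W}w^*\big(\sigma|_T\otimes\tau_0\big),\qquad \rho:=\Ind_T^S\tau .
\]
Since $\tau$ contains $\sigma|_T$, the representation $\rho$ contains $\sigma$.
The character $\chi_\tau$ is $W$-invariant and vanishes on $E$.
Conjugation by an element of $S$ acts on $T$ as an element of $W$.
So $\chi_\rho$ equals $[S:T]\,\chi_\tau$ on $T$, and it is zero outside $T$.

Let $x$ and $y$ be $\cF$-conjugate elements of $S$.
If both lie in $T$, they are $W$-conjugate by (F1), and $\chi_\rho(x)=\chi_\rho(y)$.
Otherwise each of them lies in $E$ or outside $T$, and $\chi_\rho(x)=\chi_\rho(y)=0$.
Thus $\rho$ is stable.
For the last assertion, take $\sigma$ to be induced from a faithful representation of $T$.
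\qed

\subsection{Adams operations and weights}

The results so far suffice for Theorem \ref{T1}.
To make the multiple independent of the representation, we need one more fact, which is the main theorem of \cite{JLL}.

\begin{enumerate}
\item[(F5)] For every $p$-adic unit $\zeta$ sufficiently close to $1$, there are an automorphism $\psi$ of $S$ and an automorphism $\Psi$ of $\cL$ with the following properties.
The map $\psi$ preserves $\cF$ and acts on $T$ by $t\mapsto t^\zeta$, and
\[
\Psi(P)=\psi(P),\qquad \pr(\Psi f)=\psi\,\pr(f)\,\psi^{-1},\qquad \Psi\circ\delta_P=\delta_{\psi(P)}\circ\psi .
\]
\end{enumerate}

\begin{lemma}\label{adams}
There are a power $q>1$ of $\ell$ and a natural self-equivalence $\Psi$ of $\X$ with the following property.
For each $P\in\cO$, the automorphism $\psi_P$ of $P=\pi_1\X(P)$ induced by $\Psi$ sends every $x\in P$ to a conjugate of $x^q$.
\end{lemma}

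\proof
Let $a$ be a power of $p$ divisible by the exponent of $P/P_0$ for all $P\in\cO$.
Choose a power $\zeta>1$ of $\ell$ which is congruent to $1$ modulo $a$ and to which (F5) applies.

The automorphism $\psi$ permutes the centric subgroups with $P=P^\bullet$.
For each $P\in\cL_0$, choose an isomorphism $u_P$ in $\cL$ from $\psi(P)$ to an object of $\cL_0$.
Then $f\mapsto u_Q\Psi(f)u_P^{-1}$, for $f:P\to Q$, is an automorphism of $\cL_0$, which we again call $\Psi$.
By (\ref{axC}), it acts on the subgroups $\delta_P(P)$ through the isomorphisms $\pr(u_P)\circ\psi$.
It therefore induces an automorphism of the finite category $\cO$.

We now replace $(\Psi,\zeta)$ by $(\Psi^b,\zeta^b)$ several times, for suitable positive integers $b$.
After a first replacement, $\Psi$ induces the identity of $\cO$.
It then acts on the comma categories defining $\X$, which gives a natural self-equivalence of $\X$.
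The induced automorphism $\psi_P$ is a composite of restrictions of the original $\psi$ and of isomorphisms in $\cF$.
By (F1), its restriction to $P_0$ has the form $t\mapsto w(t)^\zeta$ for some $w\in W$.

The groups $W$ and $P/P_0$ are finite.
So after a second replacement, every $\psi_P$ acts on $P_0$ by $t\mapsto t^\zeta$ and acts trivially on $P/P_0$.
A last replacement, with $b=a$, finishes the proof by Lemma \ref{conj}.
\qed

Let $d$ be a bound for $\cO$, let $q$ be as in Lemma \ref{adams}, and put
\begin{equation}\label{N}
N:=d\prod_{1\le i\le d/2}(q^i-1).
\end{equation}

\begin{proposition}\label{weights}
For every compatible family $\rho$ on $\X$, the element $N[\rho]$ lifts.
\end{proposition}

\proof
Extension of scalars along the automorphism $x\mapsto x^q$ of $k$ is a symmetric monoidal self-equivalence $\phi$ of $\V$.
Let $\Psi^*$ be precomposition with the equivalence of Lemma \ref{adams}.
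Then
\[
\theta:=\phi\circ(\Psi^*)^{-1}
\]
is a natural automorphism of the diagram of $E_\infty$-monoids $\map(\X(-),\V)$.

If a representation $\alpha$ of $P$ has Brauer character $\chi$, then $\theta(\alpha)$ has Brauer character $x\mapsto\chi(\psi_P^{-1}(x^q))$.
This equals $\chi$, because $x^q$ is conjugate to $\psi_P(x)$.
So $\theta(\alpha)\cong\alpha$.
It follows that $\theta$ preserves the subdiagram $M$ associated to $\rho$.
Hence $\theta$ acts on $K$ and on the spectral sequence (\ref{ss}), and it acts trivially on $\pi_0K$.

For each $\alpha\in I_P$, a choice of isomorphism $\theta(\alpha)\cong\alpha$ gives isomorphisms
\[
\theta(\alpha\otimes_kU)\cong\alpha\otimes_k\phi(U)
\]
which are natural and additive in $U$.
Thus, under (\ref{schur}), $\theta$ acts as $\phi$ on each factor.
By (K1), it acts on $\pi_{2i-1}K(P)$ as multiplication by $q^i$.
It therefore acts in the same way on all the groups $E_r^{s,2i-1}$.

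Let $x\in E_r^{0,0}$, so that $\theta x=x$.
If $r$ is odd, then $d_rx=0$ because $\pi_{r-1}K=0$.
If $r=2i$, then
\[
d_rx=d_r(\theta x)=\theta(d_rx)=q^i\,d_rx ,
\]
so $(q^i-1)x$ survives to the next page.
It follows that $N[\rho]$ is annihilated by $d_2,\ldots,d_d$, and Lemma \ref{holim}(b) applies.
\qed

\subsection{The main theorems}

\noindent{\em Proof of Theorem \ref{T1}.}\,\,
By Proposition \ref{stable} there is a faithful stable representation of $S$.
By Lemma \ref{isdiag} it defines a faithful compatible family on the orbit diagram $\X$.
By Theorem \ref{general} some multiple of this family has a realization.
By Proposition \ref{finite} the resulting map from $B\cG\simeq\|\X\|\pc$ is a unitary embedding.
\qed

\noindent{\em Proof of Theorem \ref{T2}.}\,\,
Let $N$ be the integer (\ref{N}), which depends only on $\cG$ and on our fixed choices.
Let $\rho$ be a stable representation, regarded as a compatible family on $\X$.
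By Proposition \ref{weights} the element $N[\rho]$ lifts, and $N\ge d$.
By Proposition \ref{destab}, the family $N\rho$ has a realization, which extends over $\|\X\|\pc\simeq B\cG$.
Its restriction to $\X(S)\simeq BS$ is homotopic to $B(\rho^{\oplus N})$.
The last assertion is Proposition \ref{finite}.
\qed

\subsection{Applications to homotopy Lie groups}

The classifying space of a $p$-compact group is that of a $p$-local compact group \cite[Theorem 10.7]{BLO}.
The same holds for the $p$-completed classifying space of a finite loop space \cite{BLO14}.
Neither statement depends on the classification of $p$-compact groups, so Theorem \ref{T1} recovers the embedding theorems of \cite{AGMV,AG,CC} by a single argument.

Theorem \ref{T1} is also an analog of the global quotient theorem of \cite{GH}, in which the group can be taken to be a completed unitary group.

\begin{corollary}
For every $p$-local compact group $\cG$, the space $B\cG$ is the homotopy quotient of an $\FF_p$-finite space by an action of $U(n)\pc$, for some $n$.
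The ring $H^*(B\cG;\FF_p)$ is a finitely generated module over $H^*(BU(n);\FF_p)$.
\end{corollary}

\proof
The loop space of $BU(n)\pc$ acts on the homotopy fiber of a unitary embedding, with homotopy quotient $B\cG$.
In the Serre spectral sequence of the embedding, the $E_2$-page is a finitely generated module over the noetherian ring $H^*(BU(n);\FF_p)$.
\qed

Let $\mathbb K(B\cG)$ be the Grothendieck group of the monoid $\coprod_n[B\cG,BU(n)\pc]$.
Let $R(\cF)$ be the group of virtual characters of $S$ that are constant on $\cF$-conjugacy classes.
Restriction to $BS$ defines a homomorphism $\mathbb K(B\cG)\to R(\cF)$.

\begin{corollary}\label{coker}
The cokernel of $\mathbb K(B\cG)\to R(\cF)$ has finite exponent.
Moreover, every unitary representation of $S$ is a summand of the representation induced by some map $B\cG\to BU(n)\pc$.
\end{corollary}

\proof
Write an element of $R(\cF)$ as a difference $\sigma-\sigma'$ of representations.
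By Proposition \ref{stable} there is a representation $\sigma''$ such that $\sigma'\oplus\sigma''$ is stable.
Then $\sigma\oplus\sigma''$ is stable as well.
Applying Theorem \ref{T2} to both shows that $N(\sigma-\sigma')$ lies in the image.
The second assertion follows from Proposition \ref{stable} and Theorem \ref{T2}.
\qed

\begin{remark}
For compact Lie groups \cite{JO} and for $p$-local finite groups \cite{CCM}, the corresponding comparison maps are isomorphisms.
We have not proved this for general $\cG$.
Our arguments also give no explicit value for the rank of an embedding.
\end{remark}

\appendix
\section{Appendix}

\subsection{Homotopy limits over bounded categories}

We collect the standard facts from \cite{BK,Woj} that were used above.

\begin{lemma}\label{holim}
Let $\cO$ be a finite category bounded by $d$.
\begin{enumerate}
\item[\rm(a)] If a functor $\Phi$ on $\cO^\op$ takes values in torsion abelian groups, then each $\lim^s\Phi$ is a torsion group.
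If it takes values in finite abelian groups, then each $\lim^s\Phi$ is finite.
\item[\rm(b)] A functor $K$ from $\cO^\op$ to connective $p$-local spectra has a natural spectral sequence with $E_2^{s,t}=\lim^s\pi_tK$.
An element of $E_2^{0,0}$ comes from $\pi_0\holim K$ if and only if it is annihilated by the successive differentials $d_r:E_r^{0,0}\to E_r^{r,r-1}$ for $2\le r\le d$.
\item[\rm(c)] Let $F$ be a functor from $\cO^\op$ to $d$-connected spaces whose homotopy groups are $\ZZ_{(p)}$-modules.
Then $\holim F$ is nonempty.
\end{enumerate}
\end{lemma}

\proof
The higher limits of $\Phi$ are the cohomology groups of a complex whose $s$-th term is a product of values of $\Phi$, indexed by the chains of $s$ composable morphisms.
There are finitely many such chains, which proves (a).

For (b) and (c), apply $\holim$ to the objectwise Postnikov tower.
The obstruction to lifting a point from stage $t-1$ to stage $t$ lies in $\lim^{t+1}\pi_t$.
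In case (c) the spaces are simply connected, so the $\pi_tF$ are well defined functors.

In case (b) the tower gives the spectral sequence.
An element annihilated by $d_2,\ldots,d_d$ lifts to stage $d-1$, and all later obstruction groups vanish.
In case (c) the stages $t\le d$ are contractible, and again all later obstruction groups vanish.
In both cases a compatible sequence of lifts determines a point of the limit of the tower, which is the homotopy limit of the original diagram.
\qed

\subsection{Some group theory}

\begin{lemma}\label{conj}
Let $P$ be a discrete $p$-toral group, let $a$ be a multiple of the exponent of $P/P_0$, and let $\zeta$ be a positive integer congruent to $1$ modulo $a$.
Suppose that an automorphism $\psi$ of $P$ acts on $P_0$ by $t\mapsto t^\zeta$ and acts trivially on $P/P_0$.
Then $\psi^a(x)$ is conjugate to $x^{\zeta^a}$ for every $x\in P$.
\end{lemma}

\proof
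Let $A:=\{x^{-1}t^{-1}xt\mid t\in P_0\}$.
This is a subgroup of the abelian group $P_0$, and it depends only on the coset $xP_0$.
For $y\in xP_0$, the set of $P_0$-conjugates of $y$ is $yA$.

The group $B:=\langle x,P_0\rangle/A$ is abelian, and $\psi$ acts on it.
Write $B$ additively and put $\varepsilon:=\psi-\zeta$.
The endomorphism $\varepsilon$ vanishes on $P_0/A$, and its image lies in $P_0/A$.
Therefore $\varepsilon^2=0$ and $a\varepsilon=0$.
Hence
\[
\psi^a=(\zeta+\varepsilon)^a=\zeta^a+a\zeta^{a-1}\varepsilon=\zeta^a
\]
on $B$.
So $\psi^a(x)\in yA$ for $y:=x^{\zeta^a}$, and $y$ lies in $xP_0$.
\qed

\end{document}
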